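# Configuration spaces of simply connected manifolds are homotopy invariant away from the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ and $N$ be homotopy equivalent closed simply connected manifolds. We prove that for every $k$ their configuration spaces of $k$ points are equivalent after inverting $2$, compatibly with the action of the symmetric group. In dimensions at least $5$, if the homotopy equivalence has normal invariant of odd order, no localization is needed.

## 1. Introduction

Let $F(M,k)\subset M^k$ be the space of $k$-tuples of distinct points. Longoni and Salvatore [LS] found homotopy equivalent lens spaces whose configuration spaces are not homotopy equivalent. A long-standing conjecture says that this cannot happen for closed simply connected manifolds. The best previous results known to me are the following.

* The stable homotopy type of $F(M,k)$ is a homotopy invariant of a closed manifold $M$ (Aouina–Klein [AK], Knudsen [Kn], Malin [Ma]). So is its loop space (Levitt [Lt]).
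* The conjecture holds for $k=2$ if $M$ is 2-connected (Levitt [Lt]), or smooth and simply connected (Schultz; see [Sc, §2]).
* For smooth simply connected $M$, the real homotopy type of $F(M,k)$ depends only on that of $M$ (Campos–Willwacher [CW], Idrissi [I]).
* The December 2026 preprint [HC] proves the conjecture for smooth $c$-connected manifolds when $c\ge2$ and $k\le c$. For arbitrary $k$ it proves the invariance of a Postnikov truncation whose degree is independent of $k$.

None of these determines the unstable homotopy type at a given prime for all $k$. We do this at all odd primes simultaneously.

Manifolds are topological. Localization and completion are the functors of Bousfield and Kan [BK]. For a finite group $G$, a *$G$-equivalence* is a zigzag of equivariant maps that are weak homotopy equivalences.

**Theorem A.** *Let $M$ and $N$ be homotopy equivalent closed simply connected manifolds. For every $k$ there is a $\Sigma_k$-equivalence*
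$$F(M,k)[\tfrac12]\simeq F(N,k)[\tfrac12].$$

In particular, the conjecture holds $p$-locally and $p$-adically for every odd prime $p$, and it holds over $\mathbb Q$. The unordered configuration spaces become equivalent when $2$ is inverted fibrewise over $B\Sigma_k$.

**Theorem B.** *Let $f\colon M\to N$ be a homotopy equivalence of closed simply connected manifolds of dimension $n\ge5$. Suppose that its normal invariant $x(f)\in H_n(N;\mathbb L)$ has odd order. Then for every $k$ there is a $\Sigma_k$-equivalence $F(M,k)\simeq F(N,k)$, and hence $F(M,k)/\Sigma_k\simeq F(N,k)/\Sigma_k$.*

By the Atiyah–Hirzebruch spectral sequence, the hypothesis holds for every $f$ if, in degrees strictly between $0$ and $n$, the groups $H^{4i}(N;\mathbb Z)$ have odd order and the groups $H^{4i+2}(N;\mathbb Z/2)$ vanish. This includes non-homeomorphic pairs, such as the $S^3$-bundles over $S^4$ in [DFW, §2].

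I do not prove the conjecture at the prime $2$ in general.

**Method.** The key idea of [Ma] is to use duality to replace $F(N,k)$ by $N^k$ modulo its fat diagonal, which is functorial for maps that are not injective. We apply this idea to a quotient map $g\colon N\to X$ with $\mathbb F_p$-acyclic fibres. Duality shows that the configurations whose points remain distinct in $X$ carry the whole $p$-adic homotopy type of $F(N,k)$.

We construct $g$ so that the obstruction to controlling $f$ over $X$ vanishes. Controlled homotopy inverses of $f$ then map any compact family of these configurations into $F(M,k)$. Duality also identifies the effect of these maps on homology, which lets us pass to a limit and then assemble the primes.

The construction of $g$ is inspired by Dranishnikov, Ferry and Weinberger [DFW]. Building on work of Edwards, Walsh and Dranishnikov, they use the $K$-acyclicity of Eilenberg–MacLane spaces to kill surgery classes by cell-like maps. That method reaches only odd torsion classes. By asking only for $\mathbb F_p$-acyclic fibres, with $p$ odd, we can kill the normal invariant of any homotopy equivalence. The compactness and arithmetic arguments of §§5–6 follow ideas of Sullivan [Su] and Wilkerson [W].

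## 2. Results quoted from geometric topology

Given a map from $B$ to a metric space $Y$, a homotopy in $B$ has *size $<\varepsilon$ over $Y$* if each track has image of diameter $<\varepsilon$ in $Y$.

Let $N$ be a closed connected manifold of dimension $n\ge5$. A surjection $q\colon N\to P$ onto a finite polyhedron is $UV^1$ if each neighbourhood $U$ of a fibre contains a neighbourhood $V$ of that fibre such that all maps $S^0\to V$ and $S^1\to V$ are null-homotopic in $U$. The preimage of a contractible open set under such a map is simply connected [La].

**(Q1) Approximation by $UV^1$ maps** (Bryant–Ferry–Mio [BFM], extending Bestvina–Walsh). There is a universal constant $C$ with the following property. Let $B$ be a connected finite polyhedron with a map to a metric space $Y$, and let $i\colon N\to B$ be a map. Suppose that, for every polyhedral pair $(D,D_0)$ of dimension $\le2$ and every $\alpha\colon D\to B$, each lift of $\alpha|D_0$ to $N$ extends to a map $\bar\alpha\colon D\to N$ such that $i\bar\alpha\simeq\alpha$ rel $D_0$ by a homotopy of size $<\mu$ over $Y$. Then $i$ is homotopic to a $UV^1$ map by a homotopy of size $<C\mu$ over $Y$.

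**(Q2) Mapping cylinder neighbourhoods** ([Q, §3], [KS]). Every compact Euclidean neighbourhood retract $E'$ lies in a finite polyhedron $P'$ with a retraction $r\colon P'\to E'$ and a homotopy $\mathrm{id}\simeq r$ rel $E'$ along whose tracks $r$ is constant. One takes a mapping cylinder neighbourhood in a Euclidean space of large dimension.

Let $\mathbb L$ be the 4-periodic, non-connective quadratic $L$-spectrum of $\mathbb Z$. The normal invariant in $[N,G/\mathrm{Top}]$ of a homotopy equivalence $f\colon M\to N$ determines, by Poincaré duality, a class $x(f)\in H_n(N;\mathbb L)$.

**(Q3) Simply connected surgery** ([KS], [R]). Suppose that $N$ is simply connected. Then $x(f)$ maps to zero in $H_n(\mathrm{pt};\mathbb L)$. Two homotopy equivalences from closed manifolds to $N$ with the same normal invariant differ, up to homotopy, by a homeomorphism of their sources.

**(Q4) Controlled surgery** (Pedersen–Quinn–Ranicki [PQR, Theorem 1]). Let $q\colon N\to P$ be a $UV^1$ map to a finite polyhedron. An element of $[N,G/\mathrm{Top}]$ whose controlled surgery obstruction in $H_n(P;\mathbb L)$ vanishes is represented, for every $\delta>0$, by a $\delta$-homotopy equivalence over $P$. The obstruction is natural in the control space, and for the normal invariant of $f$ it is $q_*x(f)$.

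Combining (Q3) and (Q4) gives the form we need.

**Lemma 2.1.** *Suppose that $N$ is simply connected, $q\colon N\to P$ is $UV^1$, and $q_*x(f)=0$. For every $\delta>0$ there are maps $f'\simeq f$ and $h\colon N\to M$, and a homotopy $f'h\simeq\mathrm{id}_N$ of size $<\delta$ over $P$.* ∎

## 3. An acyclic quotient that kills the normal invariant

Fix a prime $p$. Put $\Lambda=\mathbb L$ if $p$ is odd, and $\Lambda=\mathbb L[\frac12]$ if $p=2$.

For an open subset $V$ of a manifold, let $T(V)$ be the space of finite formal sums $\sum a_iv_i$ with $v_i\in V$, $a_i\in\mathbb F_p$ and $\sum a_i=1$. It is a translate of a topological abelian group. By the Dold–Thom theorem [Mc], $\pi_jT(V)=\widetilde H_j(V;\mathbb F_p)$, and the natural map $V\to T(V)$ induces the mod $p$ Hurewicz map.

**Lemma 3.1.** *The map $V\to T(V)$ is injective on $\mathbb F_p$-homology. If $V$ is simply connected, then so is $T(V)$, the map $\pi_2V\to\pi_2T(V)$ is onto, and $\widetilde H_*(T(V);\Lambda)=0$.*

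*Proof.* The space $K(\mathbb F_p,j)$ has a model that is a topological $\mathbb F_p$-vector space. Every map from $V$ to this model extends linearly over $T(V)$. This gives surjectivity on cohomology, hence injectivity on homology.

Let $V$ be simply connected. The assertions about $\pi_1$ and $\pi_2$ follow from the Hurewicz theorem. The space $T(V)$ is weakly equivalent to a filtered homotopy colimit of finite products of spaces $K=K(\mathbb F_p,j)$ with $j\ge2$. It therefore suffices to show that each such $K$ is $\Lambda$-acyclic.

The reduced homology of $K$ in any homology theory is $p$-power torsion. This settles the case $p=2$. For odd $p$ we may invert $2$. Then $\mathbb L[\frac12]\simeq KO[\frac12]$ [TW], which is a retract of $KU[\frac12]$. The reduced mod $p$ complex $K$-homology of $K$ vanishes by Anderson–Hodgkin [AH]. So $p$ acts invertibly on the $p$-power torsion group $\widetilde{KU}_*(K)$, and this group is zero. ∎

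For the rest of this section, $N$ is closed and simply connected of dimension $n\ge5$, and $x\in H_n(N;\Lambda)$ maps to zero in $H_n(\mathrm{pt};\Lambda)$. Call $q\colon N\to P$ *good* if $P$ is a finite polyhedron, $q$ is $UV^1$, and $q_*x=0$. The map to a point is good. We write $B(z,\varepsilon)$ for an open ball.

**Lemma 3.2.** *Let $q\colon N\to P$ be good. Fix a metric on $P$ and $\varepsilon>0$. There are a good map $q'\colon N\to P'$, a map $\omega\colon P'\to P$, and an open cover $\mathcal W$ of $P'$ such that:*

*(a) $d(\omega q'(y),q(y))<\varepsilon$ for all $y\in N$;*

*(b) if $W\in\mathcal W$ and $y\in q'^{-1}W$, then $q'^{-1}W\subset q^{-1}B(q(y),\varepsilon)$, and this inclusion is zero on reduced $\mathbb F_p$-homology.*

*Proof.* Put $\mu=\varepsilon/(2C+2)$. Triangulate $P$ so that the open star $O_\sigma$ of each simplex $\sigma$ has diameter $<\mu$. The letter $O$ will denote a union of open stars. Write $N_O=q^{-1}O$ and $N_\sigma=q^{-1}O_\sigma$. Each $N_\sigma$ is simply connected.

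*Step 1: attaching cells.* We construct a relative CW complex $(E,N)$ whose cells have dimension at least $3$ and are labelled by simplices of $P$. Let $E_O$ be the union of $N_O$ and the open cells whose label $\tau$ satisfies $O_\tau\subset O$, and put $E_\sigma=E_{O_\sigma}$. Cells labelled $\sigma$ will be attached within $E_\sigma$. At the same time we construct maps
$$t_O\colon E_O\to T(N_O)$$
that extend the natural maps on $N_O$, commute with inclusions, and are weak equivalences when $O$ is a star.

Proceed by descending induction on $\dim\sigma$. The union of $N_\sigma$ and the cells whose labels properly contain $\sigma$ is simply connected, and it already has a map to $T(N_\sigma)$. This map is 2-connected by Lemma 3.1. Attach cells of dimension at least $3$, labelled $\sigma$, to make it a weak equivalence. The maps chosen on the cells define $t_O$ for every $O$.

Since stars are contractible, $q$ extends cell by cell to a map $\omega\colon E\to P$ with $\omega(E_\sigma)\subset O_\sigma$.

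*Step 2: the class $x$ dies.* By Lemma 3.1, each map $E_\sigma\to O_\sigma$ is a $\Lambda$-homology isomorphism. The space $E_{O\cup O'}$ is the homotopy pushout of $E_O\leftarrow E_{O\cap O'}\to E_{O'}$, because this holds for the open sets $N_O$ and is preserved by attaching the cells. An intersection of stars is a star or is empty. By Mayer–Vietoris and induction on the number of stars, $\omega\colon E\to P$ is a $\Lambda$-homology isomorphism.

Since $q_*x=0$, the class $x$ vanishes in $E$. It therefore vanishes in a subcomplex $E'$ consisting of $N$ and finitely many cells. Choose $r\colon P'\to E'$ as in (Q2), and extend $\omega|E'$ to $P'$ by composing with $r$. Let $i\colon N\to P'$ be the inclusion. Then $\omega i=q$ and $i_*x=0$.

*Step 3: making the map $UV^1$.* Let $\alpha\colon(D,D_0)\to(P',N)$ be a map with $\dim D\le2$. First deform $\alpha$ into $E'$, which causes no motion over $P$. Then push it off the cells of $E'$ one at a time, in order of decreasing dimension. This is possible because the cells have dimension at least $3$.

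Points in $N$ never move, and a point that starts in a cell labelled $\sigma$ stays in $E_\sigma$. The whole homotopy thus has size $<\mu$ over $P$. By (Q1), $i$ is homotopic to a $UV^1$ map $q'$ by a homotopy of size $<C\mu$ over $P$. The map $q'$ is good and satisfies (a).

*Step 4: proof of (b).* Let $\mathcal W$ be a cover by contractible open sets $W$ with $\operatorname{diam}\omega(W)<\mu$. Let $y\in V=q'^{-1}W$. The map $i|V$ is homotopic to $q'|V$, and then to a constant, within $\omega^{-1}B$, where $B=B(q(y),(2C+1)\mu)$. Applying $r$ puts this null-homotopy in $E'\cap\omega^{-1}B$.

Let $O$ be the union of the stars meeting $B$. Then
$$E'\cap\omega^{-1}B\subset E_O,\qquad O\subset B(q(y),\varepsilon).$$
Composing the null-homotopy with $t_O$ shows that $V\to N_O\to T(N_O)$ is null-homotopic. The second map is injective on $\mathbb F_p$-homology, so the first is zero on reduced homology. ∎

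**Proposition 3.3.** *There is a surjection $g\colon N\to X$ onto a compact metric space such that:*

*(i) every fibre of $g$ has the Čech $\mathbb F_p$-cohomology of a point;*

*(ii) for every $\varepsilon>0$ there are a good map $q\colon N\to P$ and $\delta>0$ such that $d(qy,qy')<\delta$ implies $d(gy,gy')<\varepsilon$.*

*Proof.* Start with $q_0\colon N\to P_0=\mathrm{pt}$ and $\varepsilon_0=1$. Apply Lemma 3.2 to $(q_i,\varepsilon_i)$ to obtain $q_{i+1}\colon N\to P_{i+1}$, a map $\omega_i\colon P_{i+1}\to P_i$, and a cover $\mathcal W_{i+1}$. Give $P_{i+1}$ a metric for which $\omega_i$ does not increase distances, by adding the pullback of the metric of $P_i$ to any metric. Choose $0<\varepsilon_{i+1}\le\varepsilon_i/2$ so that every ball of radius $5\varepsilon_{i+1}$ lies in a member of $\mathcal W_{i+1}$.

By (a), the maps $\omega_i\cdots\omega_{j-1}q_j$ converge uniformly, as $j\to\infty$, to a map $g_i\colon N\to P_i$. These limits satisfy
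$$d(g_i,q_i)\le2\varepsilon_i,\qquad \omega_ig_{i+1}=g_i.$$
Let $X$ be the image of $g=(g_i)$ in $\prod P_i$, with the metric $\sup_i\min(2^{-i},d_{P_i})$.

If $d(q_iy,q_iy')<\varepsilon_i$, then $d(g_jy,g_jy')<5\varepsilon_i$ for all $j\le i$. Hence $d(gy,gy')\le5\cdot2^{-i}$. This proves (ii).

For (i), fix $y$ and put $V_i=q_i^{-1}B(q_iy,5\varepsilon_i)$. Each $V_i$ contains the fibre of $g$ through $y$. Conversely, if $y'$ lies in every $V_j$, then $d(g_iy,g_iy')\le9\varepsilon_j$ for all $j\ge i$. So $\bigcap V_i$ is exactly that fibre.

By (b), $\overline{V_{i+1}}\subset V_i$, and $V_{i+1}\to V_i$ is zero on reduced $\mathbb F_p$-homology, hence on reduced cohomology. The $V_i$ thus form a neighbourhood basis of the fibre, and its reduced Čech cohomology is $\varinjlim\widetilde H^*(V_i;\mathbb F_p)=0$. ∎

## 4. Duality

Let $N$ be any closed connected oriented $n$-manifold. For compact $A\subset N^k$, Poincaré duality gives an isomorphism
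$$D\colon\check H^{nk-j}(N^k,A)=H_c^{nk-j}(N^k-A)\longrightarrow H_j(N^k-A),$$
natural in $A$ and in the coefficients. If $\psi\colon N^k\to M^k$ has degree one and $A=\psi^{-1}B$ with $B$ compact, the projection formula gives
$$\psi_*D\psi^*=D\quad\text{on }\check H^*(M^k,B).\tag{1}$$

Write $\Delta_N=N^k-F(N,k)$ for the fat diagonal. A degree one homotopy equivalence $f\colon M\to N$ induces a homotopy equivalence of pairs $f^k\colon(M^k,\Delta_M)\to(N^k,\Delta_N)$. As in [Ma], we obtain an isomorphism
$$\theta=D(f^k)^*D^{-1}\colon H_*(F(N,k))\longrightarrow H_*(F(M,k)).$$
It depends only on the homotopy class of $f$ and is natural in the coefficients. It is $\Sigma_k$-equivariant, since the two orientation signs cancel.

Now let $g\colon N\to X$ be a surjection onto a compact metric space, and put
$$U=(g^k)^{-1}F(X,k),\qquad U_\varepsilon=\{y\in N^k: d(gy_a,gy_b)>2\varepsilon\text{ for all }a\ne b\}.$$
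The open sets $U_\varepsilon$ exhaust $U$. Write $\iota$ for the inclusion of any of these sets in $F(N,k)$.

**Lemma 4.1.** *If the fibres of $g$ are Čech acyclic over a field $\mathbb F$, then $\iota\colon U\to F(N,k)$ is an $\mathbb F$-homology isomorphism.*

*Proof.* We use Čech cohomology over $\mathbb F$. By the Künneth theorem, each power of $g$ has acyclic fibres. Put $A=N^k-U=(g^k)^{-1}\Delta_X$. By the Vietoris–Begle theorem, $A\to\Delta_X$ and all the maps $N^r\to X^r$ are cohomology isomorphisms.

The space $\Delta_N$ is the union of the closed sets $\{y_a=y_b\}$. Their intersections are copies of powers $N^r$, and they map to the corresponding copies of $X^r$ in $\Delta_X$. By Mayer–Vietoris, $\Delta_N\to\Delta_X$ is a cohomology isomorphism. Hence so is $\Delta_N\subset A$. It follows that $\check H^*(N^k,A)\to\check H^*(N^k,\Delta_N)$ is an isomorphism, and $D$ identifies this map with $\iota_*$. ∎

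**Lemma 4.2.** *Let $f'\simeq f$ and $h\colon N\to M$, and suppose that $f'h\simeq\mathrm{id}_N$ by a homotopy of size $<\varepsilon$ over $X$. Then $h^k$ restricts to an equivariant map $U_\varepsilon\to F(M,k)$, which induces $\theta\iota_*$ on homology with any coefficients.*

*Proof.* Put $A=N^k-U_\varepsilon$ and $A'=(h^k)^{-1}\Delta_M$. If $hy_a=hy_b$, the tracks of $y_a$ and $y_b$ share an endpoint, so their images in $X$ are within $2\varepsilon$ of each other at all times. Hence $A'\subset A$, which proves the first assertion. Moreover, the $k$-th power of the homotopy joins the identity to $(f')^kh^k$ through maps of pairs $(N^k,A')\to(N^k,A)$.

Let $z=Dc$ with $c\in\check H^*(N^k,A)$. Since $(f')^k\Delta_M\subset\Delta_N\subset A$, we can form $w=((f')^k)^*c\in\check H^*(M^k,\Delta_M)$. By the definition of $\theta$, we have $Dw=\theta\iota_*z$.

By the homotopy of pairs, the restriction of $c$ to $(N^k,A')$ equals $(h^k)^*w$. The map $h$ has degree one, so (1) gives
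$$(h^k)_*z=(h^k)_*D(h^k)^*w=Dw=\theta\iota_*z.\qquad∎$$

## 5. One prime at a time

Configuration spaces of closed simply connected manifolds of dimension at least $3$ are simply connected and have finitely generated homology.

**Proposition 5.1.** *Let $f\colon M\to N$ be a degree one homotopy equivalence of closed simply connected manifolds of dimension $n\ge5$. Suppose that $p$ is odd, or that $p=2$ and $x(f)$ has odd order. Then there is a $\Sigma_k$-equivalence $F(N,k)^\wedge_p\simeq F(M,k)^\wedge_p$ inducing $\theta$ on homology with coefficients in $\mathbb Z/p^r$ for every $r$.*

*Proof.* Apply Proposition 3.3 to the image of $x(f)$ in $H_n(N;\Lambda)$. Every good map $q$ satisfies $q_*x(f)=0$ in $H_n(P;\mathbb L)$. For $p=2$ this holds because the class has odd order and vanishes after inverting $2$. By Lemma 2.1 and Proposition 3.3(ii), the hypothesis of Lemma 4.2 can be met for every $\varepsilon>0$.

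Choose a countable free $\Sigma_k$-CW complex $Y$ with an equivariant weak equivalence $Y\to U$. We also write $\iota$ for the composite $Y\to F(N,k)$. Exhaust $Y$ by finite invariant subcomplexes $Y_1\subset Y_2\subset\cdots$. Each $Y_i$ maps into some $U_\varepsilon$. Lemma 4.2 therefore gives equivariant maps
$$\varphi_i\colon Y_i\to Z:=F(M,k)$$
that induce $\theta\iota_*$. These maps need not be compatible with one another.

Let $Z_s$ be the $s$-th Postnikov section of the $s$-th stage of the Bousfield–Kan $\mathbb F_p$-tower of $Z$. This is a tower of $\Sigma_k$-spaces with finite homotopy groups, and its homotopy limit is $Z^\wedge_p$. For fixed $j$ and $r$, the map $H_j(Z;\mathbb Z/p^r)\to\{H_j(Z_s;\mathbb Z/p^r)\}_s$ is a pro-isomorphism, by [BK, III.6] and the five lemma. In particular it is injective for large $s$.

There are only finitely many equivariant homotopy classes of maps $Y_s\to Z_s$. Those represented by some $\varphi_i$ with $i\ge s$ form an inverse system of nonempty finite sets. Choose an element of its inverse limit. Since
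$$\operatorname{Map}_{\Sigma_k}(Y,Z^\wedge_p)\simeq\operatorname{holim}_s\operatorname{Map}_{\Sigma_k}(Y_s,Z_s),$$
this element is realized by an equivariant map $\varphi\colon Y\to Z^\wedge_p$.

A class in $H_j(Y;\mathbb Z/p^r)$ comes from $Y_s$ for all large $s$. The injectivity just noted therefore gives $\varphi_*=\theta\iota_*$. By Lemma 4.1, both $\iota$ and $\varphi$ are $\mathbb F_p$-homology isomorphisms. Their $p$-completions give the required equivalence. ∎

## 6. Assembling the primes

Equivalences at each prime do not in general give an equivalence of localizations. Here they do, because they all induce the same integral isomorphism $\theta$.

Let $S$ be a nonempty set of primes. Let $R\subset\mathbb Q$ be obtained from $\mathbb Z$ by inverting the primes outside $S$, and put $\widehat R=\prod_{p\in S}\mathbb Z_p$. This ring is faithfully flat over $R$.

In this section a *module* is a finitely generated $R$-module, and $\widehat V=V\otimes_R\widehat R$. We have $\widehat V/\ell\widehat V=V/\ell V$ for all $\ell\ge1$, and $\bigcap_\ell\ell\widehat V=0$. Consequently, a group homomorphism $\widehat V\to\widehat W$ that extends a homomorphism $V\to W$ is obtained from it by tensoring with $\widehat R$.

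### Orbits

Call a group homomorphism $\Gamma\to\Gamma'$ a *completion* if it respects finite subnormal series of the two groups, with the maps on successive quotients of the form $V\to\widehat V$. An extension of completions is a completion. An action on a module is *unipotent* if it is trivial on the quotients of a finite filtration by invariant submodules.

**Lemma 6.1.** *Let $\Gamma\to\Gamma'$ be a completion. Suppose that $\Gamma$ acts unipotently on a module $V$ and that $\Gamma'$ acts compatibly on $\widehat V$. Let $v,w\in V$. Then $\operatorname{Stab}_\Gamma(v)\to\operatorname{Stab}_{\Gamma'}(v)$ is a completion, and $w\in\Gamma'v$ implies $w\in\Gamma v$.*

*Proof.* First let $\chi\colon\Gamma\to W$ and $\chi'\colon\Gamma'\to\widehat W$ be compatible homomorphisms, where $W$ is a module. We claim:

$(*)$ The image of $\chi$ is a submodule, $\operatorname{im}\chi'=\widehat{\operatorname{im}\chi}$, and $\ker\chi\to\ker\chi'$ is a completion.

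Induct on the length of the series. Let $\Gamma_1$ be the term just below $\Gamma$, with quotient module $Q$. By induction $W_1=\chi(\Gamma_1)$ is a submodule and $\chi'(\Gamma'_1)=\widehat W_1$. The induced map $\widehat Q\to\widehat W/\widehat W_1$ is obtained by tensoring $Q\to W/W_1$ with $\widehat R$. Also $\ker\chi$ is an extension of $\ker(Q\to W/W_1)$ by $\ker(\chi|\Gamma_1)$, and likewise for $\chi'$. Flatness now gives $(*)$.

Induction on the series also shows that $\Gamma$ and $\Gamma'$ have the same image under any homomorphism from $\Gamma'$ to a finite group. In particular they have the same image in each $\operatorname{Aut}(V/\ell V)$. Choose a filtration $V=V_0\supset\dots\supset V_t=0$ with $(\gamma-1)V_i\subset V_{i+1}$ for all $\gamma\in\Gamma$. Then for $\gamma'\in\Gamma'$,
$$(\gamma'-1)\widehat V_i\subset\bigcap_\ell(\widehat V_{i+1}+\ell\widehat V)=\widehat V_{i+1}.$$

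Put $\Gamma(i)=\{\gamma:\gamma v-v\in V_i\}$, and define $\Gamma'(i)$ similarly. The formula $\chi_i(\gamma)=\gamma v-v$ defines a homomorphism $\Gamma(i)\to V_i/V_{i+1}$ with kernel $\Gamma(i+1)$. By $(*)$ and induction, each $\Gamma(i)\to\Gamma'(i)$ is a completion. The case $i=t$ is the first assertion.

Suppose that $w\in\Gamma'v$ and $w-v\in V_i$. The class of $w-v$ in $V_i/V_{i+1}$ lies in $\widehat{\operatorname{im}\chi_i}$, hence in $\operatorname{im}\chi_i$ by faithful flatness. After replacing $w$ by a suitable $\gamma^{-1}w$ with $\gamma\in\Gamma(i)$, we have $w-v\in V_{i+1}$. Repeating this proves the second assertion. ∎

### Postnikov towers

Let $G$ be a finite group. We work with $G$-spaces up to $G$-equivalence, with derived mapping spaces and with Borel cohomology $H_G^*$. We consider simply connected $G$-spaces $A$ whose homotopy groups are modules, and put $\widehat A=\prod_{p\in S}A^\wedge_p$. Homology of $A$ has coefficients in $R$. By the homology of $\widehat A$ we mean $\prod_{p\in S}\varprojlim_rH_*(\widehat A;\mathbb Z/p^r)$.

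We use the following standard facts; see [BK, Chapters II, V and VI] for completion and nilpotent actions.

1. Passing from $A$ to $\widehat A$ commutes with Postnikov sections and tensors homotopy and homology groups with $\widehat R$. For a module $\pi$ with $G$-action, $H_G^j(\widehat A;\widehat\pi)=H_G^j(A;\pi)\otimes_R\widehat R$.

2. A group of homotopy classes of self-equivalences that acts unipotently on each homotopy group acts unipotently on each homology group.

3. Let $Q$ be an $(m+1)$-type with $m$-th Postnikov section $P$, top homotopy group $\pi$, and $k$-invariant $\kappa\in H_G^{m+2}(P;\pi)$. The orbit map of $\kappa$ gives a fibre sequence
$$\operatorname{Aut}_G(Q)\to\operatorname{Aut}_G(P)\times\operatorname{Aut}_G(\pi)\to\operatorname{Map}_G(P,K(\pi,m+2)).$$

By facts 1 and 3 and induction on $m$, the map $\pi_i\operatorname{Aut}_G(P)\to\pi_i\operatorname{Aut}_G(\widehat P)$ has the form $V\to\widehat V$ for $i\ge1$. The long exact sequence of fact 3 ends with
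$$\pi_1\operatorname{Aut}_G(P)\to H_G^{m+1}(P;\pi)\to\pi_0\operatorname{Aut}_G(Q)\to\operatorname{Stab}(\kappa)\to1.\tag{2}$$

When a unipotent action commutes with $G$, its filtration by powers of the augmentation ideal is $G$-invariant. The induced actions on the $\operatorname{Ext}$ groups and Borel cohomology groups below are therefore unipotent too.

**Proposition 6.2.** *Let $A$ and $B$ be such $G$-spaces, and suppose that $H=H_*(A)$ vanishes in high degrees. Let $\theta\colon H\to H_*(B)$ be an equivariant isomorphism. Suppose that a $G$-equivalence $\varphi\colon\widehat A\to\widehat B$ induces $\theta\otimes\widehat R$. Then for every $m\ge1$ there are $G$-maps*
$$A\xrightarrow{a}P\xleftarrow{b}B,$$
*both $m$-th Postnikov sections, with $a_*=b_*\theta$.*

*Proof.* Write $u=a_*\in\operatorname{Hom}(H,H_*(P))$, where homomorphisms preserve degree. Let $\Gamma\subset\pi_0\operatorname{Aut}_G(P)$ and $\Gamma'\subset\pi_0\operatorname{Aut}_G(\widehat P)$ be the stabilizers of $u$. We prove the statement by induction on $m$, together with two further assertions: $\Gamma\to\Gamma'$ is a completion, and $\Gamma$ acts unipotently on $\pi_*(P)$.

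For $m=1$ take $P$ to be a point. Assume everything for $m$. Through $a$ and $b$, the equivalence $\varphi$ induces a self-equivalence of $\widehat P$, and this lies in $\Gamma'$.

*Step 1: matching the next homotopy groups.* The relative Hurewicz theorem gives an exact sequence
$$H_{m+2}(A)\to H_{m+2}(P)\to\pi_{m+1}(A)\to H_{m+1}(A)\to H_{m+1}(P),$$
and likewise for $B$. Thus $\pi_{m+1}A$ and $\pi_{m+1}B$ are both extensions of $J=\ker u_{m+1}$ by $I=\operatorname{coker}u_{m+2}$. Let $e_A,e_B\in\operatorname{Ext}^1_{RG}(J,I)$ be their classes.

The group $\Gamma$ acts unipotently on this module through $I$. By naturality of the exact sequence, the element of $\Gamma'$ induced by $\varphi$ takes $e_A$ to $e_B$. By Lemma 6.1 we may compose $b$ with an element of $\Gamma$ to arrange $e_A=e_B$. Identify the two extensions, and call the middle term $\pi$.

*Step 2: matching the $k$-invariants.* Let $\Pi$ be the group of pairs $(\gamma,\beta)\in\Gamma\times\operatorname{Aut}_G(\pi)$ such that $\beta$ induces $\gamma_*$ on $I$ and the identity on $J$. Define $\Pi'$ similarly from $\Gamma'$ and $\widehat\pi$. There is an exact sequence
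$$0\to\operatorname{Hom}_{RG}(J,I)\to\Pi\to\operatorname{Stab}_\Gamma(e_A)\to1,$$
and a corresponding one for $\Pi'$. By Lemma 6.1, $\Pi\to\Pi'$ is a completion.

The group $\Pi$ acts unipotently on $H_G^{m+2}(P;\pi)$. The equivalence $\varphi$ gives an element of $\Pi'$ taking the $k$-invariant $\kappa$ of $A$ to that of $B$. By Lemma 6.1, some element of $\Pi$ does the same. Realize it by an equivalence of the $(m+1)$-st Postnikov sections, and use this to identify them with a single space $Q$.

We now have maps $a\colon A\to Q$ and $b\colon B\to Q$. Through them $\varphi$ induces a self-equivalence $\varphi_Q$ of $\widehat Q$, whose effect on $(\widehat P,\widehat\pi)$ lies in $\Pi'$.

*Step 3: matching the homology maps.* Let $\Theta\subset\pi_0\operatorname{Aut}_G(Q)$ be the preimage of $\Pi$, and define $\Theta'$ similarly. By (2), $\Theta$ is an extension of $\operatorname{Stab}_\Pi(\kappa)$ by the module
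$$\operatorname{coker}\bigl(\pi_1\operatorname{Aut}_G(P)\to H_G^{m+1}(P;\pi)\bigr).$$
The same description holds for $\Theta'$, so $\Theta\to\Theta'$ is a completion.

The group $\Theta$ acts unipotently on $\pi_*(Q)$, hence on $\operatorname{Hom}(H,H_*(Q))$. The element $\varphi_Q\in\Theta'$ takes $a_*$ to $b_*\theta$. By Lemma 6.1 we may compose $b$ with an element of $\Theta$ to arrange $a_*=b_*\theta$. Call this common map $u_Q$.

Finally, every self-equivalence of $Q$ fixing $u_Q$ lies in $\Theta$. Indeed, it induces some $\gamma\in\Gamma$ on $P$, and it acts on $I$ by $\gamma_*$ by naturality. It acts trivially on $J\subset H_{m+1}(Q)$ because $u_Q$ is an isomorphism in degree $m+1$. The same argument applies to $\widehat Q$. So the new groups $\Gamma$ and $\Gamma'$ are the stabilizers of $u_Q$ in $\Theta$ and $\Theta'$, and Lemma 6.1 completes the induction. ∎

## 7. Proofs of the theorems

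### Dimension at least 5

Orient $M$ and $N$ so that $f$ has degree one. For Theorem A let $S$ be the set of odd primes. For Theorem B let $S$ be the set of all primes. Put $G=\Sigma_k$, and let $A$ and $B$ be the $R$-localizations of $F(N,k)$ and $F(M,k)$.

The product over $p\in S$ of the equivalences of Proposition 5.1 satisfies the hypothesis of Proposition 6.2. Apply that proposition with $m>nk$. The homotopy fibre of $b\colon B\to P$ is $m$-connected, while $G$ acts freely on $F(N,k)$ with quotient a manifold of dimension $nk$. By obstruction theory, $F(N,k)\to A\to P$ lifts up to equivariant homotopy to a $G$-map $\psi\colon F(N,k)\to B$.

We have $b_*\psi_*=b_*\theta$, and $b_*$ is an isomorphism in degrees at most $m$. Both configuration spaces have no homology above degree $nk$, so $\psi_*=\theta$. Thus $\psi$ is an $R$-homology isomorphism of simply connected spaces, and it induces a $G$-equivalence $A\simeq B$. This proves Theorem B, and Theorem A for $n\ge5$.

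### Dimension at most 4

In dimension at most $3$ the manifolds are homeomorphic, by the classification of surfaces and Perelman's theorem. In dimension $4$, by Freedman's classification [F], [FQ], they are homeomorphic unless their common intersection form is odd and their Kirby–Siebenmann invariants differ. We treat this remaining case directly.

Suppose that $g\colon Y\to X$ collapses a compact $\mathbb Z[\frac12]$-acyclic codimension zero submanifold with bicollared boundary in a closed connected oriented manifold $Y$. Consider
$$F(Y,k)\longleftarrow(g^k)^{-1}F(X,k)\longrightarrow F(X,k).$$
Both maps are homology isomorphisms over $\mathbb Q$ and over $\mathbb F_p$ for all odd $p$. For the first this is Lemma 4.1. For the second it is the Vietoris–Begle theorem, since the map is proper and both spaces are locally contractible. Both maps therefore become $\Sigma_k$-equivalences under the Bousfield–Kan functor for $\mathbb Z[\frac12]$. It suffices to connect $M$ and $N$ by a zigzag of such collapses.

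Choose a framed link $L\subset S^3$ whose linking matrix is the intersection form, and let $W_L$ be $D^4$ with 2-handles attached along $L$. Its boundary is a homology sphere, which bounds a compact contractible manifold $C_L$ [F]. Put $M_L=W_L\cup C_L$.

Since the form is odd, the characteristic sublink of $L$ is nonempty. Form $L'$ by tying a local figure-eight knot into one of its components, keeping the framing numbers. This knot has Arf invariant one, so the Rochlin invariants of $\partial W_L$ and $\partial W_{L'}$ differ. These are the Kirby–Siebenmann invariants of $M_L$ and $M_{L'}$. Hence $M_L$ and $M_{L'}$ are homeomorphic to $M$ and $N$ in some order.

The figure-eight knot is slice in a smooth $\mathbb Z[\frac12]$-homology ball (Kawauchi; see [Le]). Summing the resulting concordance to the unknot with the product concordance of $L$ gives a concordance from $L'$ to $L$ in a $\mathbb Z[\frac12]$-homology cobordism $V$ from $S^3$ to itself. Form
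$$Y=D^4\cup V\cup(\text{2-handles along }L)\cup C_L,$$
where $D^4$ is attached at the end containing $L'$. The submanifold $D^4\cup V$ is $\mathbb Z[\frac12]$-acyclic, and
$$Y/(D^4\cup V)\cong M_L/D^4.$$

The union of $D^4$, a tubular neighbourhood of the concordance, and the 2-handles is a copy of $W_{L'}$. The framings agree because they are computed by the rational intersection form of $Y$. The inclusion $W_{L'}\subset Y$ is a $\mathbb Z[\frac12]$-homology isomorphism below degree $4$. By duality, the closure $C'$ of its complement is $\mathbb Z[\frac12]$-acyclic, and
$$Y/C'\cong W_{L'}/\partial W_{L'}\cong M_{L'}/C_{L'}.$$
These four collapses connect $M_L$ to $M_{L'}$. This completes the proof of Theorem A. ∎
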